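\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Set-theoretic complete intersections]
{Set-theoretic complete intersections of codimension two in Stein manifolds}
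\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed complex submanifold of codimension two in $\C^n$.
We prove that $Y$ is the common zero set of two entire functions, with no
restriction on $n$ or on the Chern classes of $Y$. More generally, a local
complete intersection of codimension two in a Stein manifold is a
set-theoretic complete intersection whenever its fundamental class is
torsion (Theorem~\ref{main}). It follows that every complex hypersurface in
a Stein manifold is the common zero set of two holomorphic functions.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a Stein manifold and let $Y\subset M$ be a closed complex subspace
of pure codimension $c$. One calls $Y$ a {\em local complete intersection} if
its ideal sheaf is locally generated by $c$ functions, and a {\em
set-theoretic complete intersection} if the underlying set of $Y$ is the
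common zero set of $c$ functions in $\cO(M)$. We write $[Y]\in H^{2c}(M;\Z)$
for the class dual to the fundamental cycle of $Y$.

A submanifold whose ideal is generated by $c$ global functions has trivial
normal bundle. This obstruction disappears if the equations may vanish to
higher order, and it is an old question whether every closed complex
submanifold of $\C^n$ is a set-theoretic complete intersection. For this
circle of problems and their algebraic counterparts see the surveys of
Forster \cite{Forster} and Schneider \cite{Schneider2}. Here we use holomorphic
sprays and a sequence of blow-ups to answer the question in codimension two.

\begin{theorem}\label{Cn}
Every closed complex submanifold of codimension two in $\C^n$ is the common
zero set of two entire functions. The same holds for every local complete
intersection of codimension two in $\C^n$.
\end{theorem}

The classical results rest on the Oka principle for complete intersections of
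Forster and Ramspott \cite{FR}, on Ferrand's construction of double structures
\cite{Ferrand}, and on Boraty\'nski's treatment of the case of a trivial
normal bundle \cite{Boratynski}; see \cite{BF,Schneider1}. B\u anic\u a and
Forster \cite{BF} showed in 1982 that a local complete intersection $Y$ with
$\dim Y\le 3$ and $\dim M>2\dim Y$ is a set-theoretic complete intersection.
They obtained the same conclusion for a four-dimensional submanifold
$Y\subset\C^6$ provided that $c_1(Y)^2$ is torsion. To our knowledge,
Theorem \ref{Cn} was open already for submanifolds of $\C^6$.

Theorem \ref{Cn} is the case $M=\C^n$ of the following result.

\begin{theorem}\label{main}
Let $Y$ be a local complete intersection of codimension two in a Stein
manifold $M$. If $[Y]\in H^4(M;\Z)$ is torsion, then $Y$ is a set-theoretic
complete intersection. If $Y$ is irreducible, the converse holds as well.
\end{theorem}

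If $Y\subset M$ is a hypersurface, then $Y\times\{0\}\subset M\times\C$ is a
local complete intersection of class $c_2(\cO(Y)\oplus\cO)=0$. Restricting its
two equations to $M\times\{0\}$ gives the next statement.

\begin{corollary}
Every closed complex hypersurface in a Stein manifold is the common zero set
of two holomorphic functions.
\end{corollary}

The main difficulty in Theorem \ref{main} is to find two equations in a
neighborhood of $Y$. This is a problem about vector bundles.

\begin{theorem}\label{zero-section}
Let $N$ be a holomorphic vector bundle of rank two over a Stein manifold $X$
such that $c_2(N)$ is torsion. Then there is a holomorphic map $F$ from a
neighborhood of the zero section of $N$ to $\C^2$ which vanishes exactly on
the zero section and has the same local degree on all fibers.
\end{theorem}

To prove this we blow up the zero section and choose, in the exceptional
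divisor $\PP(N)$, a hypersurface $Z$ which is finite over $X$. Then $Z$ is
Stein, and it has codimension two in the blow-up. We solve a problem of the
same kind near $Z$ and extend the solution along $\PP(N)$ by an Oka principle.
A polynomial identity shows that each such step raises the degree of the
remaining cohomological obstruction by two. After finitely many steps the
obstruction vanishes for reasons of dimension.

In \S\ref{sec:top} we recall the forms of the Oka principle that we need and
prove two lemmas from obstruction theory. A selection lemma is proved in
\S\ref{sec:selection}, and the extension along the exceptional divisor in
\S\ref{sec:extension}. In \S\ref{sec:divisor} we construct the hypersurface
$Z$. The induction is carried out in \S\ref{sec:induction}
(Theorem \ref{induction}), where we also deduce Theorems \ref{zero-section}
and \ref{main}.

\section{Extending sections without creating zeros}\label{sec:top}
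Our manifolds have pure dimension but need not be connected. We set
$H^*_\Q(X)=H^*(X;\Z)\otimes\Q$, so an integral class vanishes in $H^*_\Q(X)$
precisely when it is torsion. We freely use Cartan's Theorems A and B, the
Oka--Grauert principle \cite{Grauert}, and Siu's theorem \cite{Siu} that a
Stein subvariety has a basis of Stein neighborhoods.

The following results can all be proved by gluing holomorphic sprays over
Cartan pairs (see \cite{book}). In each of them $X$ is a Stein manifold.
\begin{itemize}
\item[(O1)] Every continuous section of a holomorphic fiber bundle over $X$
with Oka fiber is homotopic to a holomorphic section \cite{ANN}. An algebraic
manifold is Oka if it is covered by Zariski open sets isomorphic to
complements of closed algebraic sets of codimension $\ge2$ in affine space
(\cite{Gromov}, \cite[\S6.4]{book}).
\item[(O2)] Let $\Omega\to X$ be a surjective holomorphic submersion. A {\em
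fiber spray} is a holomorphic map over $X$ from a holomorphic vector bundle on
$\Omega$ to $\Omega$ which is the identity on the zero section. Assume that,
locally over $X$, there are finitely many fiber sprays whose fiber
derivatives along the zero section together span the vertical tangent bundle.
Then every continuous section of $\Omega\to X$ is homotopic to a holomorphic
one \cite[Theorem 1.1]{SUBELL}.
\item[(O3)] Let $f\colon X\to\C^2$ be holomorphic and let $Y$ be a union of
connected components of $f^{-1}(0)$. If some continuous map $X\to\C^2$ with
zero set $Y$ agrees with $f$ near $Y$, then there is a holomorphic map
$X\to\C^2$ with zero set $Y$ (\cite{FR}, \cite[Theorem 1.3]{CI}).
\end{itemize}

For a section $s=(s_1,\ldots,s_r)$ of a sum of line bundles
$E=\bigoplus L_i$ we denote by $s^{[m]}$ the section $(s_1^m,\ldots,s_r^m)$ of
$E^{[m]}=\bigoplus L_i^m$.

\begin{lemma}\label{powers}
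Let $(K,K_0)$ be a finite dimensional polyhedral pair, $E\to K$ a sum of $r$
complex line bundles, and $s$ a nowhere vanishing section over $K_0$ whose
relative Euler class in $H^{2r}(K,K_0;\Z)$ is torsion. Then, for some $m\ge1$,
the section $s^{[m]}$ extends to a nowhere vanishing section of $E^{[m]}$
over $K$. (The case $K_0=\emptyset$ is included.)
\end{lemma}

\begin{proof}
The power map $E\to E^{[m]}$ has degree $m^r$ on the punctured fibers, which
are homotopy equivalent to $S^{2r-1}$. Hence a suitable power kills the
primary obstruction. The groups $\pi_i(S^{2r-1})$, $i>2r-1$, are finite. Each
of them is annihilated by a self-map of sufficiently divisible degree, since
the telescope of such maps is the rationalized sphere. Thus, given a section
over the $i$-skeleton, a further power has vanishing obstruction cocycle and
extends over the next skeleton. The process stops after finitely many steps.
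\end{proof}

\begin{definition}
Let $E$ be a complex vector bundle of rank two over a manifold $S$, let
$Z\subset S$ be closed, and let $f$ be a continuous section of $E$, defined
near $Z$, with zero set $Z$. We call $f$ {\em extendable} if it agrees near
$Z$ with a continuous section over $S$ whose zero set is $Z$. The pullback of
the Thom class by $f$ lies in $H^4(S,S\setminus Z;\Z)$, and we denote its
image in $H^4(S;\Z)$ by $[f]$.
\end{definition}

Both extendability and the class $[f]$ are invariant under homotopies through
sections with zero set $Z$. If $f$ is extendable, then $[f]=c_2(E)$.

\begin{lemma}\label{extendable}
Let $Z$ be a closed Stein subvariety of a complex manifold $S$, let $A\to S$
be a holomorphic line bundle, and let $f$ be a holomorphic section of
$A\oplus A$ near $Z$ with zero set $Z$. If $[f]=c_1(A)^2$ in $H^4_\Q(S)$, then
there are integers $r,r'\ge1$ and a holomorphic map $\gamma$ from a
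neighborhood of $Z$ to $SL_2(\C)$ such that $(\gamma f^{[r]})^{[r']}$ is
extendable.
\end{lemma}

\begin{proof}
Choose a closed polyhedral neighborhood $W$ of $Z$ in the domain of $f$. Let
$o(f)\in H^4(\overline{S\setminus W},\partial W;\Z)=H^4(S,W;\Z)$ be the
relative Euler class of $f|_{\partial W}$. Its image in $H^4(S;\Z)$ is the
torsion class $c_1(A)^2-[f]$, and $o(f^{[r]})=r^2o(f)$. So for a suitable $r$
we have $o(f^{[r]})=\delta\eta$ with $\eta\in H^3(W;\Z)$.

Since $W$ is finite dimensional and $\pi_i(S^3)$ is finite for $i>3$, all
sufficiently divisible multiples of $\eta$ are induced by maps $W\to S^3$.
Replacing $r$ by a multiple we may therefore assume that $\eta$ is induced by
a map $\gamma\colon W\to SU(2)=S^3$. Multiplication by $\gamma^{\pm1}$ changes
the relative Euler class by $\pm\delta\eta$ (up to a common sign). Replacing
$\gamma$ by its inverse if necessary we get $o(\gamma f^{[r]})=0$, and
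Lemma \ref{powers} provides $r'$. Finally, on a Stein neighborhood of $Z$ the
map $\gamma$ is homotopic to a holomorphic map to $SL_2(\C)$.
\end{proof}

\section{Sections avoiding a family of hyperplanes}\label{sec:selection}
The next lemma will allow us to replace continuous sections over a
$\PP^1$-bundle by sections which are polynomial on each fiber. It plays the
role of Segal's theorem on spaces of rational functions \cite{Segal}. It is
important that no bound on the number of hyperplanes is required.

\begin{lemma}\label{selection}
Let $X$ be a manifold of real dimension $m$, $V\to X$ a complex vector bundle,
and $T\to X$ a proper map with finite fibers from a locally compact metrizable
space. Let $\ell_\theta\colon V_x\to\C$ $(x\in X,\ \theta\in T_x)$ be linear
forms depending continuously on $\theta\in T$. Assume that, for each $x$, any
$m+1$ or fewer of the forms $\ell_\theta$, $\theta\in T_x$, are linearly
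independent. Then $V$ has a continuous section $p$ such that
$\ell_\theta(p(x))\ne0$ for all $x\in X$ and $\theta\in T_x$.
\end{lemma}

\begin{proof}
Let $E$ be the vector space of pairs $(p,\varphi)$, where $p$ is a continuous
section of $V$ and $\varphi\colon T\to\C$ is continuous, with the compact-open
topology. Set
\[
 S(x)=\{(p,\varphi)\in E:\ |\ell_\theta(p(x))e^{-\varphi(\theta)}-1|<1
 \text{ for all }\theta\in T_x\}.
\]
As $T\to X$ is proper, every compact subset of $S(x)$ is contained in $S(x')$
for all $x'$ near $x$.

{\em Step 1: $S(x)$ is $(m-1)$-connected.}
Let $r$ be the cardinality of $T_x$ and let $\Sigma\subset V_x$ be the
complement of the hyperplanes $\ell_\theta=0$. The evaluation map
$E\to V_x\times\C^r$ is a linear surjection. It follows that $S(x)$ is
homotopy equivalent to
\[
 \{(p,\varphi)\in V_x\times\C^r:\ \ell_\theta(p)=e^{\varphi_\theta}
 \text{ for all }\theta\in T_x\},
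\]
which is the homotopy fiber of $\ell=(\ell_\theta)\colon\Sigma\to(\C^*)^r$.
It is contractible if $r\le m+1$. If $r>m+1$, let $\Sigma'$ be the
intersection of $\Sigma$ with a generic linear subspace of dimension $m+1$.
The inclusion $\Sigma'\to\Sigma$ is $m$-connected by the theorem of Hamm and
L\^e \cite{HL}. Furthermore, $\Sigma'$ is the product of $\C^*$ with the
complement of $r-1$ hyperplanes in general position in $\C^m$. By Hattori's
theorem \cite{Hattori} the latter has the homotopy type of the $m$-skeleton of
the torus $(S^1)^{r-1}$, the meridians being a basis of its first homology
group. Hence $\ell|_{\Sigma'}$ is $m$-connected, and so is $\ell$.

{\em Step 2: Selection.}
We use a standard nerve argument from the theory of continuous selections
(compare \cite{Uspenskij}). Given a locally finite open cover $\cU$ of $X$,
let $K(\cU)$ be the nerve of the family of closures of its members, and let
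$\sigma_x$ be the simplex formed by the members whose closures contain $x$.
We claim that for $k=0,\ldots,m$ there are a cover $\cU$ and a continuous map
$\chi\colon K(\cU)^{(k)}\to E$ on the $k$-skeleton such that
$\chi(\sigma_x^{(k)})\subset S(x)$ for all $x$.

For $k=0$ this follows from the openness property above. Assume it for some
$k<m$. By Step 1 the restriction of $\chi$ to $\sigma_x^{(k)}$ extends to a
map $\chi_x\colon\sigma_x^{(k+1)}\to S(x)$. Choose a neighborhood $W_x$ of $x$
such that, for $x'\in W_x$, we have $\sigma_{x'}\subset\sigma_x$ and the image
of $\chi_x$ lies in $S(x')$. Let $\cU'$ be a locally finite open refinement of
$\cU$, so fine that the closures of the vertices of any simplex of $K(\cU')$
lie in a single $W_x$. Let $\rho\colon K(\cU')\to K(\cU)$ be a refinement map.
On the $k$-skeleton take $\chi\circ\rho$. For each $(k+1)$-simplex choose a
corresponding $W_x$; then $\rho$ maps the simplex into $\sigma_x$, and we
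extend over it by $\chi_x\circ\rho$. This proves the claim.

Take $k=m$ and a partition of unity subordinate to $\cU$ with at most $m+1$
nonzero terms at each point. It defines a continuous map
$X\to K(\cU)^{(m)}$ sending $x$ into $\sigma_x$. Composing with $\chi$ we get
a continuous map $x\mapsto(p_x,\varphi_x)\in S(x)$, and $p(x)=p_x(x)$ is the
required section.
\end{proof}

\section{Extension along the exceptional divisor}\label{sec:extension}
From now on $X$ is a Stein manifold of dimension $n$ and $N\to X$ is a
holomorphic vector bundle of rank two. Let $\pi\colon P=\PP(N)\to X$ be the
bundle of lines in $N$. The {\em degree} of a line bundle on $P$ is its degree
on the fibers $P_x$; it will always be independent of $x$. For a section $b$
and a point $\theta\in P_x$ we let $\ord_\theta b$ be the order of vanishing
of $b|_{P_x}$ at $\theta$.

The blow-up $\wt N$ of $N$ along the zero section is the total space of
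$\cO(-1)\to P$, with exceptional divisor $P$. Bundles on $X$ or $P$ are pulled
back to $\wt N$ without change of notation. The tautological section $t$ of
$\cO(-1)$ on $\wt N$ has divisor $P$.

We need a general position fact. Let $b$ be a smooth section of a line bundle
on $P$, and let $W\subset P$ be a closed set, possibly empty, near which $b$
is holomorphic and $\ord_\theta b$ is bounded. Then:
\begin{itemize}
\item[(GP)] $b$ can be approximated in the fine topology by smooth sections
which equal $b$ on $W$ and have finitely many zeros on every fiber.
\end{itemize}
Indeed, the $r$-jets of germs $(\R^2,0)\to(\R^2,0)$ which do not force the
zero to be isolated lie in an algebraic set whose codimension tends to
infinity with $r$ (Tougeron \cite{Tougeron}; see also \cite[Ch.~VII]{GG}).
So (GP) follows from Thom's transversality theorem, applied to jets along the
fibers.

\begin{proposition}\label{extension}
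Let $A_1,A_2$ be holomorphic line bundles of degree $d$ on $P$, and let
$Z\subset P$ be a closed subvariety, possibly empty, which is finite over $X$.
Let $f=(a,b)$ be a holomorphic section of $A_1\oplus A_2$ on a neighborhood of
$Z$ in $\wt N$, with zero set $Z$. Assume that
\begin{itemize}
\item[(i)] $\sum_{\theta\in Z_x}\ord_\theta b\le d-2n-1$ for every $x\in X$, and
\item[(ii)] $f|_P$ is extendable on $P$.
\end{itemize}
Let $\cJ\subset\cO_{\wt N}$ be the ideal sheaf which is generated by $a,b$
near $Z$ and is trivial off $Z$. Then there is a holomorphic section of
$A_1\oplus A_2$ on $\wt N$ whose two components generate $\cJ$ in a
neighborhood of $P$ and are linearly independent on every fiber $P_x$.
\end{proposition}

\begin{proof}
Let $\cI=\cJ\otimes\cO_P$ and $\cI_x=\cJ\otimes\cO_{P_x}$. Since $(a,b)$ is a
regular sequence, $\cI$ is locally near $Z$ the cokernel of
$(b,-a)\colon\cO_P\to\cO_P^2$. By (i) this map is injective on every fiber, so
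$\cI$ is flat over $X$. The natural map $\cI_x\to\cO_{P_x}$, which we write as
$p\mapsto\bar p$, has torsion kernel. Its image is the ideal of a divisor of
degree $l_x\le d-2n-1$. Thus
\begin{equation}\label{splitting}
 \cI_x\cong\cO(-l_x)\oplus(\text{a torsion sheaf}).
\end{equation}
In particular $H^1(\cI_x(j))=0$ for $j\ge d$. By the base change theorem
$V_i=\pi_*(\cI\otimes A_i)$ is a holomorphic vector bundle with fibers
$H^0(\cI_x(d))$. It also follows from \eqref{splitting} that
\begin{equation}\label{interpolation}
 H^0(\cI_x(d))\longrightarrow\bigoplus_{\theta\in S}\cI_x(d)\otimes\C_\theta
 \quad\text{is onto if } S\subset P_x,\ \#S\le 2n+1,
\end{equation}
where $\C_\theta$ is the residue field. For $\theta\in Z$ the classes of $a$
and $b$ form a basis of $\cI\otimes\C_\theta$.

Let $\Omega\subset V_1\oplus V_2$ be the open set of pairs $(p,q)$ which
generate $\cI_x$. For such a pair, $\bar p$ and $\bar q$ generate a line bundle
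of positive degree $d-l_x$, so they are linearly independent. We shall find a
holomorphic section of $\Omega\to X$ and lift it to $\wt N$.

{\em Step 1: $\Omega\to X$ has a continuous section.}
By (ii) and (GP) we can extend $(a,b)|_P$ from a neighborhood of $Z$ to a
smooth section on $P$ with zero set $Z$, in such a way that $T=\{b=0\}$ has
finite fibers. We define linear forms $\ell_\theta$ on $V_1$ for $\theta\in T$.
If $\theta\notin Z$, set $\ell_\theta(p)=\bar p(\theta)/a(\theta)$. If
$\theta\in Z$, write $p=ua+vb$ near $\theta$ and set
$\ell_\theta(p)=u(\theta)$. The second formula is also valid at the points of
$T$ close to $Z$, and for a local holomorphic section of $V_1$ the
coefficients $u,v$ can be chosen holomorphic on an open set in $P$. Hence the
forms depend continuously on $\theta$. By \eqref{interpolation} they satisfy
the hypothesis of Lemma \ref{selection}, which gives a continuous section $p$
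of $V_1$ on which none of them vanishes.

By (i) the section $b|_{P_x}$, of degree $d$, has a zero outside $Z_x$, and
$\bar p$ does not vanish there. Therefore $T'=\{\bar p=0\}$ has finite fibers,
and $T\cap T'=Z$. We define forms $\ell'_\theta$ on $V_2$ for $\theta\in T'$.
If $\theta\notin Z$, set $\ell'_\theta(q)=\bar q(\theta)/b(\theta)$. If
$\theta\in Z$, write $p=ua+vb$ and $q=u'a+v'b$ near $\theta$ and set
\[
 \ell'_\theta(q)=(v'-u'v/u)(\theta).
\]
Since $ua+vb=0$ on $T'$, the last formula remains valid on $T'$ near $Z$, so
these forms are continuous as well. Lemma \ref{selection} gives a continuous
section $q$ of $V_2$ on which none of them vanishes. Now $p$ generates $\cI_x$
off $T'$, the section $q$ generates it on $T'\setminus Z$, and on $Z$ we have
$uv'-u'v\ne0$. Thus $(p,q)$ is a section of $\Omega$.

{\em Step 2: $\Omega\to X$ has a holomorphic section.}
We verify the hypothesis of (O2). This is a relative version, with base
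points, of the ellipticity of spaces of rational functions proved in
\cite{ADGWX}.

Over a small ball $B\subset X$ we identify $A_1$ and $A_2$ with $\cO(d)$. Near
$Z_x$ a pair $(p,q)\in\Omega_x$ differs from $(a,b)$ by an invertible matrix.
This gives the exact sequence
\begin{equation}\label{Koszul}
 0\longrightarrow\cO(-2d)\xrightarrow{(\bar q,-\bar p)}\cO(-d)^2
 \xrightarrow{(p,q)}\cI_x\longrightarrow0 .
\end{equation}
Consequently the map $H^0(\cO(d-1))^2\to H^0(\cI_x(2d-1))$,
$(u,v)\mapsto up+vq$, is an isomorphism. Conversely, if this map is onto for
some pair $(p,q)$, then the pair lies in $\Omega_x$, because $\cI_x(2d-1)$ is
globally generated. So $\Omega|_B$ is the complement of the zero set of a
determinant in $(V_1\oplus V_2)|_B$, and hence it is Stein.

The $d$-dimensional algebras $H^0(\cO_{P_x}/(\bar p))$ form a holomorphic
vector bundle $\cA$ on $\Omega|_B$ with holomorphic multiplication. By
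\eqref{Koszul} the sheaf $\cI_x(d)/\cO p$ is a free module over
$\cO_{P_x}/(\bar p)$ with generator $q$. Since $H^1(\cO_{P_x})=0$, division by
$q$ defines a surjective bundle map $Q\colon V_2\to\cA$ over $\Omega|_B$ with
kernel $\C p$. We have $Q(q)=1$, and $(p,q')\in\Omega_x$ if and only if $Q(q')$
is a unit. As $\Omega|_B$ is Stein, $Q$ has a holomorphic right inverse
$\sigma$. The formula
\[
 \cA\oplus\C\ni(\varphi,c)\longmapsto
 \bigl(p,\ q+\sigma(e^{\varphi}-1)+cp\bigr)\in\Omega_x
\]
defines a fiber spray whose fiber derivative at zero has image
$0\oplus V_{2,x}$. Interchanging $p$ and $q$ gives a second spray whose
derivative has image $V_{1,x}\oplus0$. By Step 1 and (O2) there is a
holomorphic section $(p,q)$ of $\Omega$.

{\em Step 3: Lifting to $\wt N$.}
Let $\tau\colon\wt N\to N$ be the blow-down and put
$\cJ_j=\cJ\otimes A_i\otimes\cO(j)$. Multiplication by $t$ gives exact
sequences
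\[
 0\longrightarrow\cJ_{j+1}\longrightarrow\cJ_j\longrightarrow
 \cI\otimes A_i\otimes\cO(j)\longrightarrow0 .
\]
For $j\ge0$ the last term has vanishing $R^1\pi_*$, so
$R^1\tau_*\cJ_{j+1}\to R^1\tau_*\cJ_j$ is onto. Since $\cO(1)$ is ample
relative to $\tau$, the sheaves $R^1\tau_*\cJ_j$ vanish for large $j$, locally
on $N$. Hence $R^1\tau_*\cJ_1=0$, and as $N$ is Stein we get
$H^1(\wt N,\cJ_1)=0$. Thus $p$ and $q$ lift to sections of $\cJ\otimes A_1$ and
$\cJ\otimes A_2$ on $\wt N$. By Nakayama's lemma the lifts generate $\cJ$
near $P$.
\end{proof}

\section{Hypersurfaces finite over the base}\label{sec:divisor}
We keep the notation of \S\ref{sec:extension}. The first lemma produces the
subvariety $Z$ to which Proposition \ref{extension} will be applied, and the
second one serves to verify its hypothesis (i).

\begin{lemma}\label{divisor}
Let $G,B_1,\ldots,B_j$ $(j\ge1)$ be holomorphic line bundles on $P$ such that
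$\deg G>0$ and $c_1(G)c_1(B_1)\cdots c_1(B_j)=0$ in $H_\Q^*(P)$. If $j=1$,
assume also that $\deg B_1\ne0$. Then there are arbitrarily large $m$ for which
$G^m$ has a holomorphic section $g$ such that $Z=\{g=0\}$ is finite over $X$
and $c_1(B_1)\cdots c_1(B_j)=0$ in $H^*_\Q(U)$ for some neighborhood $U$ of $Z$.
\end{lemma}

\begin{proof}
Suppose first that $j=1$. Let $A_1$ be a positive power of $G$ and $A_2$ a
nonzero power of $B_1$, of the same degree $d>2n$. By Lemma \ref{powers} we may
assume that $A_1\oplus A_2$ has a nowhere vanishing continuous section.
Proposition \ref{extension}, applied with the empty subvariety, gives a nowhere
vanishing holomorphic section $(g,s)$ on $P$ such that $g$ is not identically
zero on any fiber. The section $s$ trivializes $A_2$ near $\{g=0\}$.

Now let $j\ge2$. By Lemma \ref{powers} there are arbitrarily large $m$ and
nowhere vanishing smooth sections $(g_0,s)$ of $G^m\oplus B$, where
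$B=\bigoplus B_i^m$. We may assume that $\nu=\deg G^m\ge2n$ and, by (GP), that
$T=\{s=0\}$ has finite fibers. Apply Lemma \ref{selection} to $V=\pi_*G^m$ and
the forms $p\mapsto p(\theta)/g_0(\theta)$, $\theta\in T$. We get a continuous
section $p$ of $V$ with no zeros on $T$. The rank of $V$ exceeds $n$, so after
a small perturbation $p(x)\ne0$ for all $x$. Let $D_x$ be the divisor of $p(x)$.

Consider the holomorphic fiber bundle over $X$ whose fiber over $x$ consists
of the pairs $(D,\sigma)$, where $D$ is an effective divisor of degree $\nu$ on
$P_x$ and $\sigma\in H^0(B\otimes\cO_D)$ is nonzero at every point of $D$. This
fiber is the complement of a closed algebraic set of codimension $j\ge2$ in an
algebraic vector bundle over $\PP^\nu$, so it is Oka. The bundle has a
continuous section $(D_x,\sigma_x)$. Indeed, given a Hermitian metric on $B$,
the condition
\[
 \operatorname{Re}\langle\sigma_x(\theta),s(\theta)\rangle>0
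 \quad\text{for all }\theta\in D_x
\]
is open and convex, and it can be satisfied at each point $x$; so a partition
of unity applies.

By (O1) this section is homotopic to a holomorphic one. The first component of
the latter is a holomorphic line subbundle of $V$, homotopic to $\C p$. It is
therefore trivial, and is spanned by a holomorphic section $g$. The second
component gives a nowhere vanishing section of $B$ on $\{g=0\}$, so $c_j(B)$
vanishes on a neighborhood of this set.
\end{proof}

\begin{lemma}\label{generic}
Let $Z\subset P$ be a closed subvariety which is finite over $X$, $U$ a Stein
neighborhood of $Z$, and $\Lambda\to U$ a holomorphic vector bundle. Let $\Phi$
be a holomorphic function on a neighborhood of $\Lambda|_Z$ in $\Lambda$, with
values in a line bundle pulled back from $U$. Assume that for each
$\theta\in Z$ the restriction of $\Phi$ to $\Lambda_\theta$ is a nonzero
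polynomial of degree at most $D$, where $D\ge1$. Then $\Lambda$ has a
holomorphic section $\lambda$ such that
\[
 \sum_{\theta\in Z_x}\ord_\theta(\Phi\circ\lambda)\le Dn
 \quad\text{for all }x\in X.
\]
\end{lemma}

\begin{proof}
Fix $\theta\in Z_x$, an integer $1\le r\le n+1$, and a coordinate $w$ on $P_x$
centered at $\theta$. We claim that the condition
\begin{equation}\label{order}
 \ord_\theta(\Phi\circ\lambda)>D(r-1)
\end{equation}
has codimension at least $r$ in the space of $Dn$-jets of $\lambda|_{P_x}$ at
$\theta$. Represent jets by polynomials in $w$. Choose linear fiber coordinates
$(\lambda_1,\lambda')$ in which $\Phi|_{\Lambda_\theta}$ is, up to a constant,
monic in $\lambda_1$, and fix $\lambda'(w)$. If \eqref{order} holds, then
$\lambda_1(0)$ is one of finitely many values. Near each of them the
Weierstrass preparation theorem writes $\Phi(w,\lambda_1,\lambda'(w))$ as a
unit times a product of at most $D$ factors $\lambda_1-\psi_i(w)$, where the
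$\psi_i$ are Puiseux series. By \eqref{order} one of the series
$\lambda_1(w)-\psi_i(w)$ has order $>r-1$. This leaves finitely many
possibilities for the first $r$ Taylor coefficients of $\lambda_1$, and the
claim follows.

Since $U$ is Stein, there is a finite dimensional space $\cW$ of holomorphic
sections of $\Lambda$ which interpolates arbitrary $Dn$-jets at any $n+1$
points. (Multiply finitely many generating sections by polynomials of bounded
degree in the components of an embedding of $U$.) Suppose that
$\lambda\in\cW$ violates the conclusion at $x$. Then there are distinct points
$\theta_i\in Z_x$ and integers $r_i\ge1$ with $\sum r_i=n+1$ such that
\eqref{order} holds for each pair $(\theta_i,r_i)$. The tuples $(\theta_i)$
form a complex space of dimension at most $n$. For a fixed tuple the conditions
have codimension at least $n+1$ in $\cW$. Thus the bad sections lie in the
projections of finitely many complex spaces of dimension less than $\dim\cW$,
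and almost every $\lambda\in\cW$ will do.
\end{proof}

\section{Equations for the zero section}\label{sec:induction}
For the induction we must allow equations with values in a line bundle, and we
must keep track of their orders of vanishing.

\begin{definition}
Let $L\to X$ be a holomorphic line bundle. A {\em defining pair} for $N$ with
values in $L$, of {\em order} $d\ge1$ and {\em multiplicity} $\mu$, is a fiber
preserving holomorphic map $F=(F_1,F_2)$ from a neighborhood of the zero
section of $N$ to $L\oplus L$ with the following properties. The zero set of
$F$ is the zero section. On every fiber $N_x$ the Taylor series of $F_1$ and
$F_2$ begin with linearly independent forms of degree $d$, and the local degree
of $F$ at the origin equals $\mu$.
\end{definition}

If $F$ is such a pair, then so is $\gamma F$ for every holomorphic map
$\gamma\colon X\to SL_2(\C)$. Also, $F^{[r]}$ is a defining pair with values in
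$L^r$, of order $rd$ and multiplicity $r^2\mu$. Note that $F$ pulls back the
Thom class of $L\oplus L$ to $\mu$ times the Thom class of $N$.

For $1\le i\le k$ consider the polynomials
\[
 \rho_{k,i}(\alpha,\beta,h)=(k+1-i)^2\alpha-2i(k+1-i)h+i^2\beta,
 \qquad R_k=\prod_{i=1}^k\rho_{k,i}.
\]
Interchanging $\alpha$ and $\beta$ takes $\rho_{k,i}$ to $\rho_{k,k+1-i}$, so
$R_k$ is symmetric in $\alpha,\beta$. Substituting the Chern roots of $N$ for
$\alpha,\beta$ we obtain a class $R_k(N,h)\in H^{2k}_\Q(X)$ for every
$h\in H^2_\Q(X)$. For example $R_2(N,0)=4c_1(N)^2+9c_2(N)$, so the case $k=2$,
$h=0$ of the next theorem has the hypothesis of B\u anic\u a and Forster.

\begin{theorem}\label{induction}
Let $N$ be a holomorphic vector bundle of rank two over a Stein manifold $X$,
let $h\in H^2_\Q(X)$, and let $k\ge1$. Assume that
\[
 c_2(N)=h^2\quad\text{and}\quad R_k(N,h)=0\qquad\text{in }H^*_\Q(X).
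\]
Then there are an integer $d\ge1$, a holomorphic line bundle $L$ with
$c_1(L)=kdh$ in $H^2_\Q(X)$, and a defining pair for $N$ with values in $L$, of
order $d$ and multiplicity $(kd)^2$.
\end{theorem}

\begin{proof}
We use induction on $k$, simultaneously for all Stein manifolds. On $P$ put
$\alpha=c_1(\cO(-1))$ and $\beta=c_1(N)-\alpha$. These are the Chern roots of
$N$, so $\alpha\beta=h^2$ and $R_k(\alpha,\beta,h)=0$. The classes
$\alpha,\beta,h$ have degrees $-1,1,0$. Every class in $H^2_\Q(P)$ has a
positive multiple which is the Chern class of a holomorphic line bundle.

We first explain how Proposition \ref{extension} yields defining pairs. Suppose
that it applies with $A_1=A_2=A=L\otimes\cO(d)$, and let $(p,q)$ be the section
which it provides. Then $(t^dp,t^dq)$ is a section of $L\oplus L$ on $\wt N$
whose zero set near $P$ is $P$. It descends to $N$. On $N_x$ its components
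have the linearly independent leading forms $p|_{P_x},q|_{P_x}$, and their
strict transforms are $\{p=0\}$ and $\{q=0\}$. By Noether's formula for
intersection numbers under a blow-up, the local degree on $N_x$ is
\begin{equation}\label{Noether}
 d^2+\sum_{\theta\in Z_x}\deg_\theta\bigl(f|_{\wt N_x}\bigr),
\end{equation}
where $\deg_\theta$ denotes the local degree at $\theta$.

Let $k=1$. Then $\alpha+\beta=2h$, and hence $(h-\alpha)^2=0$. Choose $d>2n$ and
$L$ with $c_1(L)=dh$, so that $c_1(A)^2=0$. After replacing $d$ by a multiple
and $L$ by the corresponding power, Lemma \ref{powers} gives a nowhere
vanishing continuous section of $A\oplus A$. Proposition \ref{extension} with
$Z=\emptyset$ yields a defining pair of order $d$ and multiplicity $d^2$.

Assume now that $k\ge2$ and that the theorem holds for $k-1$.

{\em Step 1: The cohomology classes.}
Define classes in $H^2_\Q(P)$ by
\[
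 \alpha'=\frac{k+1}{k}\,\alpha,\qquad
 \beta'=\frac{\alpha-2kh+k^2\beta}{k(k+1)},\qquad
 h'=h-\frac{\alpha}{k}.
\]
The numerator of $\beta'$ is $\rho_{k,k}(\alpha,\beta,h)$, and $\beta'$ has
degree $(k-1)/k>0$. From $\alpha\beta=h^2$ we get
\begin{equation}\label{conic}
 \alpha'\beta'=h'^{\,2}.
\end{equation}
Comparing coefficients, with the help of $(k-i)(k+1)+i=k(k+1-i)$, gives
\[
 \rho_{k-1,i}(\alpha',\beta',h')=\frac{k}{k+1}\,\rho_{k,i}(\alpha,\beta,h),
 \qquad 1\le i\le k-1.
\]
Therefore $\beta'R_{k-1}(\alpha',\beta',h')$ is a rational multiple of
$R_k(\alpha,\beta,h)$, and so
\begin{equation}\label{product}
 \beta'\,R_{k-1}(\alpha',\beta',h')=0\quad\text{in }H^*_\Q(P).
\end{equation}

{\em Step 2: Application of the inductive hypothesis.}
By \eqref{product} we can apply Lemma \ref{divisor} to line bundles whose Chern
classes are positive multiples of $\beta'$ and of the $k-1$ factors of
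$R_{k-1}(\alpha',\beta',h')$. (For $k=2$ the only factor is a positive multiple
of $4\alpha-4h+\beta$, which has degree $-3\ne0$.) We obtain a line bundle $G$
with a holomorphic section $g$ such that $Z=\{g=0\}$ is finite over $X$, and
$R_{k-1}(\alpha',\beta',h')=0$ on a neighborhood $U\subset P$ of $Z$. Since $Z$
is Stein, we may take $U$ to be Stein. Replacing $G$ and $g$ by a power we
arrange that $2c_1(G)=s\beta'$, where $s$ is a positive integer divisible by
$k$, and that
\begin{equation}\label{nu}
 \nu:=\deg G=\frac{s(k-1)}{2k}\ge4n+1 .
\end{equation}
Set $e=s(k+1)/k$ and $N'=\cO(-e)\oplus G^2$. The Chern roots of $N'$ are
$s\alpha'$ and $s\beta'$, and the section $v_0=(t^e,g^2)$ of $N'$ on $\wt N$
has zero set $Z$.

By \eqref{conic} the inductive hypothesis applies to the bundle $N'|_U$ and the
class $sh'$. It gives a defining pair $F'$ of some order $d'$ and multiplicity
$\mu'=((k-1)d')^2$, with values in a line bundle $L'\to U$ of class
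$(k-1)d'sh'$. Put
\begin{equation}\label{d}
 d=2\nu d',\qquad\text{so that}\qquad kd=(k-1)d's .
\end{equation}
We are free to replace $F'$ by $F'^{[r]}$; this multiplies $d'$ and $d$ by $r$
and preserves all these relations. So we may assume that $kdh=c_1(L)$ for a
holomorphic line bundle $L$ on $X$. The bundle $A=L\otimes\cO(d)$ has class
$kdh-d\alpha=kdh'$, which on $U$ equals the class of $L'$ in $H^2_\Q(U)$. After
passing to a further power we may identify $L'$ with $A|_U$.

The composition $F'\circ v_0$ is a section of $A\oplus A$ near $Z$ with zero
set $Z$. On $P$ its class is
\[
 [F'\circ v_0|_P]=\mu'c_2(N')=\mu's^2h'^{\,2}=c_1(A)^2\quad\text{in }H^4_\Q(P).
\]
By Lemma \ref{extendable} we may shrink $U$, replace $F'$ by
$(\gamma F'^{[r]})^{[r']}$, and replace $L$ and $A$ by the corresponding
powers, so that $F'\circ v_0|_P$ becomes extendable. From now on $F'$, $d'$
and $d$ are fixed.

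{\em Step 3: Lowering the order along the fibers.}
The section $F'\circ v_0$ vanishes on $Z_x$ to total order at least
$2\nu d'=d$, which is too much for Proposition \ref{extension}. We correct this
by two shears. For a holomorphic section $\lambda=(\lambda_1,\lambda_2)$ of
\[
 \Lambda=\bigl(\cO(-e)\otimes G^{-1}\bigr)\oplus\bigl(\cO(e)\otimes G^2\bigr)
\]
over $U$ we define the following section of $N'$ over the part of $\wt N$ lying
above $U$:
\[
 v_\lambda=\bigl(t^e+\lambda_1g,\ \ g^2+\lambda_2(t^e+\lambda_1g)\bigr).
\]
Its zero set is $Z$ for every $\lambda$. Scaling $\lambda$ to zero shows that
the restriction to $P$ of $f=(a,b):=F'\circ v_\lambda$ is extendable.

On $P$ we have $v_\lambda=g\cdot(\lambda_1,\,g+\lambda_1\lambda_2)$. Since
$F'_2$ vanishes to order $d'$ along the zero section, it follows that
$b|_P=g^{d'}\cdot(\Phi\circ\lambda)$, where $\Phi$ is holomorphic near
$\Lambda|_Z$ and does not depend on the choice of $\lambda$. For $\theta\in Z$
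we have
\[
 \Phi|_{\Lambda_\theta}=\lambda_1^{d'}H_\theta(1,\lambda_2),
\]
where $H_\theta\ne0$ is the leading form of $F'_2$ on $N'_\theta$. This is a
nonzero polynomial of degree at most $2d'$. Choose $\lambda$ by
Lemma \ref{generic}. Using \eqref{nu} and \eqref{d} we get, for every $x\in X$,
\[
 \sum_{\theta\in Z_x}\ord_\theta b\le d'\nu+2d'n=d-d'(\nu-2n)\le d-2n-1 .
\]

{\em Step 4: Conclusion.}
The section $f$ now satisfies both hypotheses of Proposition \ref{extension},
and it only remains to evaluate \eqref{Noether}. Let $\theta\in Z_x$. Deforming
$\lambda$ to zero, and the base point of $F'$ to $\theta$, keeps the zero of
$f|_{\wt N_x}$ at $\theta$ isolated. Hence its local degree is $\mu'$ times that
of $(t^e,g^2)$, that is, $2e\mu'\ord_\theta g$. Thus \eqref{Noether} equals
\[
 d^2+2e\nu\mu'=d^2+\frac{k^2-1}{k^2}\,s^2\mu'=d^2+(k^2-1)d^2=(kd)^2 .
\]
This completes the induction.
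\end{proof}

\begin{proof}[Proof of Theorem \ref{zero-section}]
Take $h=0$ and $k>\dim X$. Then $H^{2k}_\Q(X)=0$, so Theorem \ref{induction}
gives a defining pair $F$ with values in a line bundle $L$ whose Chern class is
torsion. Some power $L^r$ is holomorphically trivial, and $F^{[r]}$ is the
required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cJ_Y$ be the ideal sheaf of $Y$. The locally free sheaf $\cJ_Y/\cJ_Y^2$ on
the Stein space $Y$ is the image of an idempotent matrix over $\cO(Y)$. Extend
this matrix holomorphically to $M$ and take, near $Y$, its spectral projection
for the eigenvalues close to $1$. This gives a vector bundle $N^*$ of rank two
on a Stein neighborhood $X$ of $Y$ which restricts to $\cJ_Y/\cJ_Y^2$. By
Theorem B the surjection $N^*\to\cJ_Y/\cJ_Y^2$ lifts to $\cJ_Y$. After shrinking
$X$ the lift is a section $\sigma$ of $N$ whose zero scheme is $Y$. In
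particular $c_2(N)=[Y]|_X$ is torsion.

Let $F$ be given by Theorem \ref{zero-section} and let $\mu$ be its local
degree. The map $f=F\circ\sigma$, with values in $\C^2$, is holomorphic near
$Y$, its zero set is $Y$, and the class $[f]=\mu[Y]\in H^4(M;\Z)$ is torsion.
By Lemma \ref{extendable}, with $A$ trivial, we may assume that $f=(f_1,f_2)$
is extendable on $M$. Theorem B gives a holomorphic map $\wt f\colon M\to\C^2$
which is congruent to $f$ modulo the ideal $(f_1,f_2)^2$ along $Y$. Near $Y$ we
then have $|\wt f-f|\le|f|/2$. So $Y$ is a union of connected components of
$\wt f^{-1}(0)$, and the germ of $\wt f$ along $Y$ is extendable. By (O3) there
is a holomorphic map $M\to\C^2$ with zero set $Y$.

Conversely, suppose that $Y$ is irreducible and is the zero set of a
holomorphic map $f\colon M\to\C^2$. Then $[f]=0$, while $[f]$ and $[Y]$ are both
positive multiples of the class of the reduction of $Y$. Hence $[Y]$ is
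torsion.
\end{proof}

Our proof uses that the fibers of the exceptional divisor are rational curves,
and the sprays in \S\ref{sec:extension} are transcendental. It does not answer
the following questions.

\begin{problem}
Is every closed complex submanifold of codimension $c\ge3$ in $\C^n$ a
set-theoretic complete intersection? If the submanifold in Theorem \ref{Cn} is
algebraic, can the two functions be chosen to be polynomials?
\end{problem}

\end{document}
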